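\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathcal O}
\newcommand{\cl}{\mathrm{Cl}}
\newcommand{\rt}{\mathrm{R}_t}
\newcommand{\rr}{\mathrm{R}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coroll}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}

\title{Steinitz classes and Galois module classes of symmetric and alternating extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Let $k$ be a number field and $G$ a finite group. The Steinitz classes of the tame $G$-extensions of $k$ are conjectured to form a subgroup of $\cl(k)$. A stronger conjecture says that the classes of their rings of integers form a subgroup of the locally free class group $\cl(\oo_kG)$.

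We prove the stronger conjecture, with an explicit description of the subgroup, for all symmetric groups, and more generally for all Weyl groups and their quotients. We prove the conjecture on Steinitz classes for all alternating groups. No hypothesis is made on $k$. For $G=S_n$ or $A_n$ with $n\geq4$, the realizable Steinitz classes are exactly the $d$-th powers in $\cl(k)$, where $d=|G|/(2\exp G)$.

\section*{Introduction}

For an extension $K/k$ of number fields, the top exterior power of the $\oo_k$-module $\oo_K$ defines an ideal class $\st(K/k)$, the \emph{Steinitz class}. If $K/k$ is tame and Galois with group $G$, then $\oo_K$ is locally free over $\oo_kG$. It therefore has a class $[\oo_K]\in\cl(\oo_kG)$, which determines $\st(K/k)$. Letting $K$ run over the tame Galois extensions of $k$ with a chosen isomorphism $\mathrm{Gal}(K/k)\cong G$, we obtain the sets of \emph{realizable classes}
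\[\rt(k,G)=\{\st(K/k)\}\subseteq\cl(k),\qquad \rr(\oo_kG)=\{[\oo_K]\}\subseteq\cl(\oo_kG).\]
Both are conjectured to be subgroups; see \cite{Cobbe2,CC} for the first and \cite{AM} for the second, which goes back to McCulloh. Either conjecture contains the inverse Galois problem for $G$ over $k$.

McCulloh \cite{McC} proved both conjectures for abelian groups. Steinitz classes are known for $A_4$ and $S_4$ \cite{GS1,GS2}, for the semidirect products treated by Cobbe \cite{Cobbe1,Cobbe2}, and for the groups of odd order treated in \cite{CC}. For Galois module classes see \cite{BS1,BS2,So}. Agboola and McCulloh \cite{AM} showed that $\rr(\oo_kG)$ is a group if $|G|$ is odd and prime both to the class number and to the number of roots of unity of $k$. All these groups are solvable. To our knowledge neither conjecture has been established over all number fields for any nonsolvable group.

In this paper we prove the following results for every number field $k$.
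\begin{itemize}
\item If $G$ is a symmetric group, or any quotient of a Weyl group, then $\rr(\oo_kG)$ is the subgroup $\Sigma(k,G)$ of Definition \ref{sigma} (Theorem \ref{weyl}).
\item If $G=S_n$ or $G=A_n$, with $n\geq4$, then
\[\rt(k,G)=\cl(k)^{|G|/(2\exp G)}\]
(Corollary \ref{stweyl} and Theorem \ref{alt}).
\end{itemize}
For Weyl groups with a factor of type $D$ or $E$ we use an estimate from a preprint of Oller \cite{Ol}. Nothing else depends on that preprint. For alternating groups we determine the Steinitz classes only, and not $\rr(\oo_kA_n)$.

The class field theory constructions used for solvable groups are not available here, so we specialize families of polynomials instead. The class of a specialization is a product of local terms. A squarefree sieve makes these terms trivial outside a chosen finite set of primes, and at the chosen primes we let the family degenerate so as to produce prescribed inertia groups.

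Several ingredients come from earlier work. The local calculation of Proposition \ref{local} is a form of McCulloh's Stickelberger factorization \cite{AM}. The use of polynomials with split derivative to make the sieve possible is due to Kedlaya \cite{Ke}. Vemulapalli \cite{Ve} applied it to show that every ideal class is the Steinitz class of an extension of degree $n$, not required to be Galois; this is the closest earlier result. Realizing $A_n$ by functions whose derivative is nearly a square goes back to Hilbert (see \cite{Se}) and Mestre \cite{Me}. Tame $A_n$-extensions of $\Q$ were constructed by Plans and Vila \cite{PV}, and specializations with restricted discriminant are studied in \cite{Ko}.

\section{Preliminary results}

The letter $v$ denotes a finite place of $k$ and also its normalized valuation. We write $\p_v$, $k_v$, $\oo_v$ and $q_v$ for the prime ideal, the completion, its ring of integers and the size of the residue field. The letter $l$ denotes a prime number. A \emph{$G$-algebra} is an \'etale algebra which is Galois with group $G$.

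\begin{teo}\label{stdisc}
Let $K/k$ be a tame Galois extension whose group $G$ has noncyclic Sylow $2$-subgroups, and let $e_v$ be its ramification indices. Then $\st(K/k)$ is the class of
\[\prod_v\p_v^{E(e_v)},\qquad\text{where }E(e)=\frac{(e-1)|G|}{2e}.\]
\end{teo}

\begin{proof}
Combine Theorems 1.1 and 1.2 of \cite{Cobbe2}.
\end{proof}

\begin{teo}\label{spec}
Let $\Delta\in k[z_1,\dots,z_N]$ be squarefree, and consider a $G$-torsor over the open set $\Delta\neq0$, with fibres $K_z$. For almost all $v$ the following holds for all $z\in\oo_v^N$ with $\Delta(z)\neq0$.
\begin{enumerate}
\item[(a)] If $\Delta(z)$ is a unit, then $K_z$ is unramified.
\item[(b)] Suppose that $v(\Delta(z))=1$, or that $z$ reduces to a smooth point of $\Delta=0$ modulo $\p_v$. Then the inertia group of $K_z$ is generated by $\sigma^{v(\Delta(z))}$, where $\sigma$ generates an inertia group of the torsor along the component of $\Delta=0$ through the reduction of $z$.
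\end{enumerate}
\end{teo}

\begin{proof}
For almost all $v$ the polynomial $\Delta$ is primitive over $\oo_v$ and the torsor extends over the complement of $\Delta=0$ in $\mathbb A^N_{\oo_v}$. This gives (a). In (b) the divisor $\Delta=0$ is regular at the reduction of $z$, and its generic points have characteristic $0$. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, over the strict henselization at that point the torsor is induced from a Kummer cover $y^e=\Delta$ with group $\langle\sigma\rangle$. Now pull back along $z$. For $N=1$ see also \cite{Be}.
\end{proof}

For each fixed $v$, the isomorphism class of $K_z$ is a locally constant function of $z$, by Krasner's lemma. We use this without further comment.

\begin{lemma}\label{sieve}
Let $F\in k[t]$ be a separable product of polynomials of degree at most $2$. Let $S$ be a finite set of places such that, for $v\notin S$, $F$ has coefficients in $\oo_v$ and takes a unit value on $\oo_v$. Given nonempty open sets $\Omega_v\subseteq k_v$ for $v\in S$, there is $t\in k$ which lies in every $\Omega_v$ and satisfies $v(t)\geq0$ and $v(F(t))\leq1$ for all $v\notin S$.
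\end{lemma}

\begin{proof}
We may enlarge $S$, requiring at each new place that $t$ be integral and $F(t)$ a unit. So assume that outside $S$ the factors of $F$ are integral with unit leading coefficients, that $F$ has separable reduction there, and that $\deg F\sum_{v\notin S}q_v^{-2}<1/2$. The conditions at $S$ and the integrality outside $S$ hold on a coset of a fractional ideal $\mathfrak a$ supported on $S$. Put $\nu=[k:\Q]$. The number of elements of this coset in a ball of radius $X$ in $k\otimes\mathbb R$ is asymptotic to a positive multiple of $X^\nu$.

For $v\notin S$, the condition $v(F(t))\geq2$ defines at most $\deg F$ classes modulo $\mathfrak a\p_v^2$. It forces $\p_v^2$ to divide the value of a single factor, so $q_v=O(X^\nu)$ unless $F(t)=0$. Distinct elements of one class are at distance $\gg q_v^{2/\nu}$, so each class has $O(X^\nu q_v^{-2}+1)$ elements in the ball. Hence the places with $q_v>M$ exclude $O(X^\nu/M)+o(X^\nu)$ elements. For fixed $M$, the places with $q_v\leq M$ exclude asymptotically at most half of the elements. Take $M$ large, and then $X$ large.
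\end{proof}

\begin{defn}
A finite group is \emph{$\Q$-split} if it is generated by involutions and all its complex representations can be defined over $\Q$.
\end{defn}

Weyl groups are $\Q$-split \cite[Theorem 6.3.8]{GP}, and so are their quotients.

Let $G$ be $\Q$-split, let $R_G$ be its group of virtual characters and let $J$ be the group of finite id\`eles of $k$. For a commutative $\Q$-algebra $A$ and a unit $\mu$ of $AG$, the homomorphism $\Det(\mu):R_G\to A^\times$ sends the character of a representation to the determinant of $\mu$ on it. For an element $a$ generating a normal basis of a $G$-algebra, the \emph{resolvent} is
\[(a|\chi)=\Det\Big(\sum_{g\in G}g(a)g^{-1}\Big)(\chi).\]
It satisfies $(\mu a|\chi)=\Det(\mu)(\chi)\,(a|\chi)$ and $g(a|\chi)=\det_\chi(g)\,(a|\chi)$.

\begin{teo}\label{hom}
For a $\Q$-split group $G$,
\[\cl(\oo_kG)\cong\Hom(R_G,J)\Big/\Hom(R_G,k^\times)\prod_v\Det(\oo_vG^\times).\]
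Let $K$ be a tame $G$-algebra, with $K=kG\,b$ and $\oo_K\otimes\oo_v=\oo_vG\,a_v$. Then $[\oo_K]$ is represented by $\chi\mapsto((a_v|\chi)/(b|\chi))_v$. The value of this map at the regular character represents the Steinitz class.
\end{teo}

\begin{proof}
See \cite[Chapter I, \S\S2 and 4]{Fr}. The infinite places can be omitted because $kG$ is a product of matrix rings over $k$. The last assertion holds because the value of $\Det(\mu)$ at the regular character is the determinant of multiplication by $\mu$.
\end{proof}

For the same reason $\Det(\oo_vG^\times)$ is open in $\Hom(R_G,k_v^\times)$. It equals $\Hom(R_G,\oo_v^\times)$ when $v\nmid|G|$.

\begin{teo}\label{taylor}
Let $F_0\subseteq F_0'$ be finite unramified extensions of $\Q_p$. The elements of $\Det(\oo_{F_0'}G^\times)$ fixed by $\mathrm{Gal}(F_0'/F_0)$ are those of $\Det(\oo_{F_0}G^\times)$.
\end{teo}

\begin{proof}
This is the unramified case of Taylor's fixed point theorem \cite[Theorem 6]{Ta}.
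\end{proof}

\section{Some general results}

In this section $G$ is $\Q$-split. Fix involutions $\sigma_1,\dots,\sigma_r$ whose images form a basis of $G/G'$, and let $\omega_1,\dots,\omega_r:G\to\{\pm1\}$ be the dual basis.

Let $\chi$ be the character of a representation $V$, and write the eigenvalues of $g\in G$ as $e^{2\pi i\theta}$ with $0\leq\theta<1$. McCulloh's Stickelberger pairing $\langle\chi,g\rangle$ is the sum of these $\theta$. Since $V$ is defined over $\Q$,
\[\langle\chi,g\rangle=\tfrac12(\dim V-\dim V^g).\]
We extend the pairing bilinearly and put $m_i(\chi)=2\langle\chi,\sigma_i\rangle$. Then $\det_\chi=\prod_i\omega_i^{m_i(\chi)}$.

\begin{defn}\label{sigma}
Let $L$ be the group of formal sums $\lambda=\sum n_gg$, with $n_g\in\Z$, such that $\prod g^{n_g}\in G'$. For $\lambda\in L$ all the numbers $\langle\chi,\lambda\rangle$ are integers. For $y\in J$ we write $y^\lambda$ for the map $\chi\mapsto y^{\langle\chi,\lambda\rangle}$, and $[y^\lambda]$ for its class in $\cl(\oo_kG)$. We let $\Sigma(k,G)$ be the subgroup generated by all the $[y^\lambda]$.
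\end{defn}

In a $G$-algebra $K$ over $k$ or $k_v$, choose invertible elements $\delta_i$ with $g\delta_i=\omega_i(g)\delta_i$, and put $\delta^\chi=\prod_i\delta_i^{m_i(\chi)}$. Then $\delta_i^2$ and $(a|\chi)/\delta^\chi$ lie in the base field.

If $K$ is tame over $k_v$ and $\oo_K=\oo_vG\,a$, we let $\gamma_v(K,\delta)\in\cl(\oo_kG)$ be the class of the map $\chi\mapsto(a|\chi)/\delta^\chi$, placed at $v$. It does not depend on $a$. For a tame $G$-algebra $K$ over $k$, Theorem \ref{hom} gives
\begin{equation}\label{product}
[\oo_K]=\prod_v\gamma_v(K\otimes k_v,\delta),
\end{equation}
and almost all factors are trivial.

\begin{prop}\label{local}
Let $K$ be a tame $G$-algebra over $k_v$, with inertia group $\langle\tau\rangle$. Let $\pi$ be a uniformizer of $k_v$ and put $n_i=v(\delta_i^2)$. Then $\lambda=\tau-\sum_in_i\sigma_i$ lies in $L$, and there are $u_i\in\oo_v^\times$ such that
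\[\gamma_v(K,\delta)=[\pi^\lambda]\prod_i[u_i^{2\sigma_i}].\]
In particular $\gamma_v(K,\delta)=[\pi^\lambda]$ if $v\nmid|G|$.
\end{prop}

\begin{proof}
Let $e$ be the order of $\tau$. Let $F'$ be a sufficiently large finite unramified extension of $k_v$, with Frobenius $\Fr$. Then $K\otimes F'$ has a component $F'(\varpi)$, with $\varpi^e=\pi$, whose stabilizer is $\langle\tau\rangle$. The element $a'=\frac1e\sum_{j=0}^{e-1}\varpi^j$ of this component generates $\oo_K\otimes\oo_{F'}$ over $\oo_{F'}G$. Diagonalizing $\tau$ shows that, in this component,
\[(a'|\chi)=\varpi^{e\langle\chi,\tau\rangle}.\]
The group $G$ acts simply transitively on the pairs formed by a component and an $e$-th root of $\pi$ in it. Hence $\Fr(a')=ga'$ for some $g\in G$.

Let $F_0\subseteq k_v$ and $F_0'\subseteq F'$ be the maximal subfields unramified over $\Q_p$. For $s\in G$ of order $o$, let $\theta$ be a generator of trace $1$ of a normal integral basis of the unramified extension of $F_0$ of degree $o$. Put
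\[\mu_s=\sum_{j=0}^{o-1}\Fr^j(\theta)s^j\in\oo_{F_0'}G.\]
This is a unit, since the square of its determinant on the regular representation of $\langle s\rangle$ is the discriminant of the basis. Moreover $\Fr(\mu_s)=\mu_ss^{-1}$. So $a=\mu_ga'$ is fixed by $\Fr$, and it generates $\oo_K$ over $\oo_vG$.

Let $I$ be the set of $i$ with $\omega_i(g)=-1$. The map $\Det(\mu_g)\prod_{i\in I}\Det(\mu_{\sigma_i})^{-1}$ is fixed by $\Fr$, so it lies in $\Det(\oo_vG^\times)$ by Theorem \ref{taylor}. Also $\Det(\mu_{\sigma_i})(\chi)=\xi_i^{m_i(\chi)}$, where $\xi_i=\theta-\Fr(\theta)$ is a unit. Put $\xi_i=1$ for $i\notin I$.

The tame quadratic algebra $k_v[\delta_i]$ is ramified exactly when $n_i$ is odd. Thus $\omega_i(\tau)=(-1)^{n_i}$, and $\lambda\in L$. In our component write $\delta_i=\varpi^{en_i/2}\eta_i$, with $\eta_i$ a unit, and put $u_i=\xi_i/\eta_i$. Then, modulo $\Det(\oo_vG^\times)$,
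\[\frac{(a|\chi)}{\delta^\chi}\equiv\pi^{\langle\chi,\lambda\rangle}\prod_iu_i^{m_i(\chi)}.\]
Taking $\chi=\omega_i$ shows that $u_i\in k_v$. This proves the formula.
\end{proof}

\begin{coroll}\label{upper}
For every tame $G$-algebra $K$ over $k$ we have $[\oo_K]\in\Sigma(k,G)$.
\end{coroll}

\begin{proof}
Apply Proposition \ref{local} to each factor of (\ref{product}).
\end{proof}

We now turn to the opposite inclusion.

\begin{defn}\label{rich}
Let $\Delta=\Delta_1\cdots\Delta_r\in k[z_1,\dots,z_N]$ be squarefree. Consider a $G$-torsor over $\Delta\neq0$, together with functions $\delta_i$ on it such that $\delta_i^2=\Delta_i$ and $g\delta_i=\omega_i(g)\delta_i$. We call this a \emph{rich family} if the following hold.
\begin{enumerate}
\item The inertia groups along $\Delta_i=0$ are conjugate to $\langle\sigma_i\rangle$, and $\Delta_i=0$ contains a $k$-point which is smooth on $\Delta=0$.
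\item For every $v$, some $z\in\oo_v^N$ has a completely split fibre. For almost all $v$ and every $g\in G$, some $z\in\oo_v^N$ has a fibre with inertia group $\langle g\rangle$.
\item There is a finite set $S_0$ with this property. For every finite $S\supseteq S_0$ and all nonempty open sets $\Omega_v\subseteq\oo_v^N$ ($v\in S$), some $z\in\oo_k^N$ lies in every $\Omega_v$ and satisfies $v(\Delta(z))\leq1$ for all $v\notin S$.
\end{enumerate}
\end{defn}

\begin{prop}\label{lower}
Suppose that $G$ is a quotient of a product of $\Q$-split groups having rich families. Let $c\in\Sigma(k,G)$ and let $T$ be a finite set of places. Then there is a tame Galois field extension $K/k$ with group $G$ and $[\oo_K]=c$, in which the places of $T$ split completely and every cyclic subgroup of $G$ is an inertia group.
\end{prop}

\begin{proof}
First suppose that $G$ itself has a rich family. Write $\gamma_v(z)$ for the invariant of a tame fibre $K_z$ over $k_v$. It is locally constant in $z$. Indeed, nearby fibres are isomorphic, and their $\delta_i$ correspond up to signs and factors close to $1$. Such factors are harmless because $\Det(\oo_vG^\times)$ is open, and so are the signs because $(-1)^{2\sigma_i}=\Det(\sigma_i)$.

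By the same openness, the homomorphisms $y\mapsto[y^\lambda]$ all factor through one ray class group $C$. Let $H\subseteq\Sigma(k,G)$ be generated by the classes which are of the form $\gamma_v(z)$, with $z\in\oo_v^N$, for infinitely many $v$. We claim that $H=\Sigma(k,G)$.

Fix $y\in C$. Infinitely many primes lie in the class $y$. For almost all of them, condition 1 and Hensel's lemma give a point $z$ with $v(\Delta_i(z))=2$ which reduces to a smooth point of $\Delta=0$. Its fibre is unramified by Theorem \ref{spec}, so $\gamma_v(z)=[y^{-2\sigma_i}]$ by Proposition \ref{local}. Hence this class is in $H$. Similarly, condition 2 shows that for each $g\in G$ the group $H$ contains $[y^\lambda]$ for some $\lambda=g-\sum n_i\sigma_i\in L$. These $\lambda$ and the $2\sigma_i$ generate $L$, which proves the claim.

Now enlarge $T$ so that it contains $S_0$, the places dividing $|G|$ and the exceptional places of Theorem \ref{spec}. Choose local points with split fibres at the places of $T$. At further places choose local points whose inertia groups represent all the cyclic subgroups of $G$. The product of the invariants $\gamma_v$ chosen so far lies in $\Sigma(k,G)$. Since this group is finite and equal to $H$, we can choose points at finitely many more places so that the total product is $c$. Let $S$ be the set of all the places used.

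By condition 3 there is $z\in\oo_k^N$ close to the chosen points, with $v(\Delta(z))\leq1$ outside $S$. At a place outside $S$, either $\Delta(z)$ is a unit and the fibre is unramified, or $v(\Delta_i(z))=1$ for one $i$ and the inertia group is conjugate to $\langle\sigma_i\rangle$. In both cases $\gamma_v(z)=1$. So $K_z$ is tame and has class $c$. The stabilizer of a component of $K_z$ meets every conjugacy class of $G$, so it equals $G$. Hence $K_z$ is a field.

Next, a product of two rich families, with polynomials $\Delta$ and $\Delta'$, is rich. Condition 1 is clear. Condition 2 holds because in a $\Q$-split group the generators of a cyclic subgroup are all conjugate. For condition 3, choose the first point $z$. Then add to $S$ the other places dividing $\Delta(z)$, and require $\Delta'$ to be a unit there when choosing the second point. This is possible if $S_0$ is large enough.

Finally, let $\bar G=G/D$ be a quotient. The trace from $K$ to $K^D$ takes local normal integral bases to local normal integral bases. So $[\oo_{K^D}]$ is obtained from $[\oo_K]$ by restriction to $R_{\bar G}$. This restriction maps $\Sigma(k,G)$ onto $\Sigma(k,\bar G)$: any lift of an element of the lattice $L$ of $\bar G$ can be moved into the lattice $L$ of $G$ by adding an element of $D$, and $D$ pairs trivially with $R_{\bar G}$.
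\end{proof}

\begin{lemma}\label{monic}
Condition 3 of Definition \ref{rich} holds if $\Delta$ is a constant times a product of polynomials which are monic of degree $1$ or $2$ in the last variable $t$.
\end{lemma}

\begin{proof}
Let $S_0$ contain the places where the constant is not a unit, where some factor is not integral, or where $q_v\leq\deg_t\Delta$. We may assume that the $\Omega_v$ are products. Choose the first $N-1$ coordinates in $\oo_k$, subject to the local conditions, so that $\Delta$ stays separable in $t$. Then apply Lemma \ref{sieve}.
\end{proof}

\section{Symmetric groups and other Weyl groups}

We begin with $W(B_n)=\{\pm1\}^n\rtimes S_n$, of which $S_n$ is a quotient.

\begin{prop}\label{Bn}
For $n\geq2$ the group $W(B_n)$ has a rich family.
\end{prop}

\begin{proof}
Take as variables $a_1,\dots,a_{n-1}$, $b_1,\dots,b_{2n}$ and $t$, and put
\[f(x)=n\int_0^x\prod_i(y-a_i)\,dy,\qquad Q(x)=\prod_j(x-b_j).\]
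The torsor consists of the orderings $\theta_1,\dots,\theta_n$ of the roots of $f-t$, together with square roots $y_s$ of the $Q(\theta_s)$. Let $\sigma_1$ be a transposition and $\sigma_2$ a single change of sign. With $\delta_1=\prod_{s<s'}(\theta_s-\theta_{s'})$ and $\delta_2=\prod_sy_s$ we have
\[\Delta_1=\pm n^n\prod_i(t-f(a_i)),\qquad\Delta_2=\prod_j(t-f(b_j)).\]
The factors are distinct. In particular $f(a_i)\neq f(a_{i'})$, as one sees by taking all the $a$'s real and distinct, with $a_i$ and $a_{i'}$ adjacent. Along $t=f(a_i)$ two roots are exchanged, and along $t=f(b_j)$ one square root changes sign. This gives condition 1, and Lemma \ref{monic} gives condition 3.

For condition 2, fix $v$ and a partition $n=\ell_1+\dots+\ell_s$. Let $M$ be a large multiple of $2\cdot n!$, and put
\[r_i=\pi^{Mi},\qquad f_0=\prod_i(x-r_i)^{\ell_i}.\]
The critical points of $f_0$ other than the $r_i$ are the $s-1$ zeros of $\sum\ell_i/(x-r_i)$. Substitute $x=r_iX$, with $i<s$, and let $M\to\infty$. The equation tends to
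\[\frac{\ell_i}{X-1}+\frac{\ell_{i+1}+\dots+\ell_s}{X}=0,\]
which has a simple nonzero rational solution. So for large $M$ all the critical points of $f_0$ lie in $\oo_v$. Therefore, for every $t_0\in\oo_v$, the polynomial $f_0-t_0$ has the form $f-t$ with integral parameters.

Taking all $\ell_i=1$, $t_0=0$ and all $b_j=1$ gives a split fibre.

Now let $v\nmid n!$, and let $g$ have signed cycles of lengths $\ell_i$. Take $v(t_0)$ large and congruent to $1$ modulo $2\cdot n!$. There are $\ell_i$ roots $\theta$ of $f_0-t_0$ close to $r_i$, and for them $\ell_i\,v(\theta-r_i)\equiv1\pmod{2\cdot n!}$. So $k_v(\theta)$ is totally ramified of degree $\ell_i$, and $\theta-r_i$ has odd normalized valuation in it. The elements $\theta-1$ and $\theta-r_{i'}$, for $i'\neq i$, have even valuation. For each negative cycle of $g$ put one $b_j$ equal to the corresponding $r_i$, and put the remaining $b_j$ equal to $1$. Then $\sqrt{Q(\theta)}$ is ramified over $k_v(\theta)$ exactly for the negative cycles. So a generator of the inertia group is conjugate to $g$.
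\end{proof}

For the other types we use the reflection representation $V$. Basic invariants $z_1,\dots,z_N$, of degrees $2=d_1\leq\dots\leq d_N$, identify $V/G$ with affine space. Let $\sigma_i$ represent the conjugacy classes of reflections. Let $\delta_i$ be the product of the positive roots belonging to the class of $\sigma_i$, and put $\Delta_i=\delta_i^2$. The complement of the reflecting hyperplanes is a $G$-torsor over $\Delta\neq0$.

A scalar $\alpha\in k^\times$ acts on $V/G$ by $z_i\mapsto\alpha^{d_i}z_i$. A point of $\oo_v^N$ is \emph{minimal} if $v(z_i)<d_i$ for some $i$. The height of an orbit is the weighted projective height, formed from $\max_i|z_i|_w^{1/d_i}$ at all places $w$, with normalized absolute values.

\begin{teo}[Oller]\label{oller}
Let $G$ be irreducible of type $D$ or $E$, and put $\kappa=\sum d_i$. Consider the $k^\times$-orbits in $k^N$ of height less than $X$. Only $o(X^\kappa)$ of them have a minimal local representative with $v(\Delta)\geq2$ at some place with $q_v>X^{1/2}$.
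\end{teo}

\begin{proof}
Take $M=X^{1/2}$ in the two estimates of \cite[Theorem 1.2]{Ol}, and keep only the prime ideals in the sums. The exponent written $\dim V$ there is our $\kappa$.
\end{proof}

\begin{prop}\label{other}
If $G$ is of type $G_2$, $F_4$, $D_n$, $E_6$, $E_7$ or $E_8$, then $V\to V/G$ gives a rich family.
\end{prop}

\begin{proof}
Condition 1 follows by considering a rational point of $V$ lying on exactly one reflecting hyperplane.

By Hilbert's Theorem 90, the twist of $V$ by a $G$-algebra over $k_v$ is a vector space. So every such algebra is a fibre, and after scaling it is a fibre over an integral point. For $v\nmid|G|$, the element $g^{q_v}$ is conjugate to $g$, so there is a tame $G$-algebra with inertia group $\langle g\rangle$. This proves condition 2.

We check condition 3. For $G_2$ each $\Delta_i$ has degree $6=d_N$, and for $F_4$ each $\Delta_i$ has degree $24=2d_N$. A Coxeter element has a regular eigenvector, at which $z_1,\dots,z_{N-1}$ vanish. Hence each $\Delta_i$ is, up to a constant, monic of degree $1$ or $2$ in $z_N$, and Lemma \ref{monic} applies.

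Let $G$ be of type $D$ or $E$. As in Lemma \ref{sieve}, we may enlarge $S$ until $\sum_{v\notin S}q_v^{-2}$ is as small as we wish. We replace the $\Omega_v$ by a congruence class on which $v(z_1)$ is constant for each $v\in S$. Consider the points of this class with $Y^{d_i}\leq|z_i|\leq2Y^{d_i}$ at every complex embedding. With $\nu=[k:\Q]$, there are $\asymp Y^{\nu\kappa}$ of them, and their heights are $O(Y^\nu)$.

Since $\Delta$ is squarefree, it has $O(q_v^{2N-2})$ zeros modulo $\p_v^2$. The counting argument of Lemma \ref{sieve} then shows that a positive proportion of our points satisfy both
\[v(z_1)\leq1\ \text{ for all }v\notin S,\qquad v(\Delta(z))\leq1\ \text{ for all }v\notin S\text{ with }q_v\leq Y^\nu.\]
These points are minimal outside $S$. If two of them differ by a scalar $\alpha$, then $\alpha$ is a unit with bounded archimedean absolute values. So each orbit contains a bounded number of them. By Theorem \ref{oller}, only $o(Y^{\nu\kappa})$ of them have $v(\Delta(z))\geq2$ at a place with $q_v>Y^\nu$.
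\end{proof}

\begin{teo}\label{weyl}
Let $k$ be a number field and let $G$ be a quotient of a Weyl group, for instance $G=S_n$. Then
\[\rr(\oo_kG)=\Sigma(k,G).\]
In particular $\rr(\oo_kG)$ is a group. Each of its classes is realized by a field in which any prescribed finite set of primes splits completely.
\end{teo}

\begin{proof}
\begin{enumerate}
\item[$\subseteq$] This is Corollary \ref{upper}.
\item[$\supseteq$] We have $W(C_n)=W(B_n)$, and $W(A_{n-1})$ is a quotient of $W(B_n)$. So $G$ is a quotient of a product of the groups in Propositions \ref{Bn} and \ref{other}. Apply Proposition \ref{lower}.\qedhere
\end{enumerate}
\end{proof}

The theorem covers, for example, the simple group $\mathrm{Sp}_6(2)=W(E_7)/\{\pm1\}$.

\begin{coroll}\label{stweyl}
For $G$ as in Theorem \ref{weyl} we have $\rt(k,G)=\cl(k)^d$, where $d$ is the greatest common divisor of the integers $\sum n_gE(o(g))$, for $\sum n_gg\in L$. If $G=S_n$ with $n\geq4$, then $d=|G|/(2\exp G)$.
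\end{coroll}

\begin{proof}
The regular character pairs with $g$ to give $E(o(g))$. So the first assertion follows from Theorems \ref{hom} and \ref{weyl}.

For $S_n$ with $n\geq4$, the number $d_0=|G|/(2\exp G)$ is an integer dividing every $E(o(g))$. Hence $d_0\mid d$. Let $\sigma$ be a transposition. Since $2\sigma\in L$, $d$ divides $|G|/2$. For odd $l\leq n$, a cycle whose length is the largest power of $l$ not exceeding $n$ lies in $L$, and it shows that $l\nmid d/d_0$. Finally, let $g$ be a cycle whose length is the largest power of $2$ not exceeding $n$. Then $g-\sigma\in L$, and $(E(o(g))-E(2))/d_0$ is odd because $o(g)\geq4$.
\end{proof}

\textbf{Example.} Let $G=S_5$. Extension of scalars to a maximal order sends $[\oo_K]$ to a family of ideal classes $(x_\chi)$, indexed by the irreducible characters, with $x_\chi=1$ for the trivial character. Order the others as $\mathrm{sgn},4,4',5,5',6$. Here $4$ is the standard character, $5$ occurs in the action on pairs, and a prime denotes the twist by $\mathrm{sgn}$. The pairings with $L$ are spanned by
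\begin{gather*}
(1,1,3,2,3,3),\quad(0,1,1,1,1,2),\quad(0,1,1,2,2,2),\\
(0,2,2,2,2,2),\quad(0,1,0,1,0,1),\quad(0,1,0,1,1,1).
\end{gather*}
These span a lattice of index $2$ in $\Z^6$. It follows that a family $(x_\chi)$ is realizable if and only if $x_{\mathrm{sgn}}x_4x_{4'}x_6$ is a square in $\cl(k)$.

\section{Alternating groups}

In this section $n\geq5$, $G=A_n$ and $d=|G|/(2\exp G)$. The Sylow $2$-subgroups of $G$ are noncyclic, so $d$ is an integer. For $e$ dividing $\exp G$ we have
\begin{equation}\label{ratio}
E(e)/d=(e-1)\exp(G)/e.
\end{equation}
Let $m$ be the largest power of $2$ with $m\leq n-2$. It is the $2$-part of $\exp G$, so $E(e)/d$ is odd exactly when $m\mid e$.

We work over a field of characteristic $0$, and define a function $\phi$ and a linear form $\Lambda$ on polynomials as follows.
\begin{itemize}
\item If $n$ is odd, $\phi$ is any monic quadratic polynomial with distinct roots $\rho_1,\rho_2$, and $\Lambda(P)=(\rho_2-\rho_1)^{-1}\int_{\rho_1}^{\rho_2}\phi P\,dx$.
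\item If $n$ is even, $\phi=x^{-3}$ and $\Lambda(P)$ is the residue of $\phi P$ at $0$.
\end{itemize}

\begin{defn}
Let $P$ be a polynomial with $\Lambda(P)\neq0$, and put $b=\Lambda(xP)/\Lambda(P)$. If $n$ is even, assume also that $bP(0)\neq0$. A rational function $f$ is \emph{attached to} $P$ if
\[f'=\phi\cdot P\cdot(x-b).\]
It is \emph{special} if moreover it has degree $n$ and $P=c\,(x-b')\prod_{i=1}^r(x-a_i)^2$, with $c$, $b'$ and the $a_i$ in the base field.
\end{defn}

Since $\Lambda((x-b)P)=0$, attached functions exist. For odd $n$ they are polynomials with $f(\rho_1)=f(\rho_2)$, and we call this common value $t_*$. For even $n$ they are Laurent polynomials with a double pole at $0$, and we put $t_*=\infty$.

Special functions are parametrized by a nonempty open subset $U$ of an affine space. The coordinates are $c$, $b'$, the $a_i$, the constant term of $f$ and, for odd $n$, the two coefficients of $\phi$. We write $c_1=f(b)$ and $c_2=f(b')$, and we call $f$ \emph{generic} if $c_1$, $c_2$, $t_*$ and the $f(a_i)$ are all distinct.

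For a finite noncritical value $t$, let $A_f(t)$ be the \'etale algebra of the fibre $f=t$. The discriminant of $f-t$, or of $x^2(f-t)$ for even $n$, is $\kappa\prod(t-f(p))$. Here $p$ runs over the zeros of $f'$ with multiplicity, and $\kappa$ is a nowhere vanishing regular function on $U$. Hence for special $f$
\begin{equation}\label{disc}
\operatorname{disc}A_f(t)=\kappa(t-c_1)(t-c_2)\quad\text{modulo squares}.
\end{equation}
We call $t$ a \emph{$G$-value} of $f$ if this discriminant is a square. If $c_1\neq c_2$, this means that
\[u^2=\kappa\,\frac{t-c_1}{t-c_2}\]
for some $u$ in the base field.

\begin{lemma}\label{generic}
The generic functions form a dense open subset of $U$. If $f$ is generic over $k$, the splitting field of $f(x)=t$ is a regular $G$-extension of $k(u)$. Its branch points are the roots of a separable product $F=\prod_jF_j$ of monic quadratic polynomials, one for each branch point $t_j\neq c_1,c_2$ of $f$. The ramification index $e_j$ over the roots of $F_j$ is
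\[\begin{array}{ll}
3&\text{for }t_j=f(a_i),\\
2&\text{for }t_j=t_*,\ n\text{ odd},\\
n&\text{for }t_j=\infty,\ n\text{ odd},\\
n-2&\text{for }t_j=t_*=\infty,\ n\text{ even}.
\end{array}\]
\end{lemma}

\begin{proof}
Over $\mathbb C$ there are only finitely many covers of given degree with given branch points. So the critical values determine $f$ up to finitely many choices and a substitution $x\mapsto\alpha x+\beta$, where $\beta=0$ for even $n$.

For odd $n$ we have $\dim U=r+5$, and the map $(c_1,c_2,t_*,f(a_1),\dots,f(a_r))$ to $\mathbb A^{r+3}$ has fibres of dimension at most $2$. For even $n$ we have $\dim U=r+3$, and the corresponding map to $\mathbb A^{r+2}$ has fibres of dimension at most $1$. In both cases the map is dominant. This proves the first assertion.

Let $f$ be generic. Its geometric monodromy group is transitive and is generated by the branch cycles at the finite branch points. These are two transpositions, $r$ three-cycles and, for odd $n$, one double transposition. Each of them preserves every block of a system of blocks of size at least $2$; for the double transposition this uses that $n$ is odd. So the group is primitive. It contains a transposition, and hence it is $S_n$.

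By (\ref{disc}) the fixed field of $A_n$ is $k(u)$. The map $u\mapsto t$ is ramified exactly over $c_1$ and $c_2$, and it absorbs the ramification there. Every other branch point $t_j$ has two preimages. They are the roots of $F_j=u^2-\kappa(t_j-c_1)/(t_j-c_2)$, which is read as $u^2-\kappa$ when $t_j=\infty$.
\end{proof}

Let $f$ be generic. If $u\in k_v$ is not a root of $F$ and its fibre is tame, with ramification index $e(u)$, we define the \emph{weight}
\[w_v(u)=E(e(u))-\sum_jE(e_j)\,v(F_j(u)).\]
It is a multiple of $d$. If $u$ comes from a $G$-value $t$, then $e(u)$ is the ramification index of the splitting field of $A_f(t)$, and we also write $e(t)$ and $w_v(t)$. Every fibre is tame when $v\nmid n!$.

\begin{prop}\label{pencil}
Let $f$ be a generic special function over $k$ which has a $G$-value with tame fibre at each place dividing $n!$. Let $T$ be a finite set of places not dividing $n!$. For each $v\in T$ let $u_v,u_v'\in k_v$ be points at which $F$ does not vanish, and put $\beta_v=w_v(u_v')-w_v(u_v)$. Then there is $x_0\in\cl(k)^d$ such that
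\[x_0\prod_{v\in I}[\p_v]^{\beta_v}\in\rt(k,G)\qquad\text{for every }I\subseteq T.\]
The extensions can be chosen to ramify at some place outside any given finite set.
\end{prop}

\begin{proof}
Let $S$ contain $T$, the places dividing $n!$ and the places which are exceptional for Theorem \ref{spec} or Lemma \ref{sieve}. At each place of $S\setminus T$ fix a point $u_v$ with tame fibre.

The cover is regular. So every conjugacy class of $G$ is the Frobenius class of a fibre over $k_v$, for almost all $v$ (see \cite{Ek}). Add to $S$ one such place and point for each conjugacy class. Add also a new place, as large as we like, with a point $u_v$ such that $v(F(u_v))=1$. Put $x_0=\prod_{v\in S}[\p_v]^{w_v(u_v)}$.

By Lemma \ref{sieve} there is $u\in k$ which is close to $u_v'$ for $v\in I$ and to $u_v$ for $v\in S\setminus I$, and which is integral with $v(F(u))\leq1$ outside $S$. Its fibre $K$ is tame. It is a field because of the Frobenius conditions, and it is ramified at the last place added. By Theorem \ref{spec}, $w_v(u)=0$ for $v\notin S$. The ideal $\prod_jF_j(u)^{E(e_j)}\oo_k$ is principal, so Theorem \ref{stdisc} gives $\st(K/k)=\prod_{v\in S}[\p_v]^{w_v(u)}$.
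\end{proof}

It remains to construct special functions over the fields $k_v$. We build them from functions of smaller degree.

\begin{lemma}\label{glue}
Let $f$ be attached to $P$ over $k_v$, with a pole of order $M\geq1$ at infinity, and let $t$ be a noncritical value. For $j\in\{1,2\}$, let $f_\epsilon$ be attached to $(1-\epsilon x)^jP$ and have the same constant term as $f$. For all sufficiently small $\epsilon\neq0$,
\[A_{f_\epsilon}(t)\cong\begin{cases}A_f(t)\times k_v&\text{if }j=1,\\ A_f(t)\times k_v[\sqrt{-M(M+2)}]&\text{if }j=2.\end{cases}\]
\end{lemma}

\begin{proof}
The function $f_\epsilon$ is defined for small $\epsilon$, and its coefficients tend to those of $f$. So $\deg f$ points of the fibre tend to the points of the fibre of $f$. Moreover $\epsilon^Mf_\epsilon(x/\epsilon)$ tends to a nonzero multiple of $\int_0^xy^{M-1}(1-y)^j\,dy$. Hence the other $j$ points, multiplied by $\epsilon$, tend to the nonzero roots of this polynomial. For $j=1$ there is one such root, and it is rational. For $j=2$ they are the roots of
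\[\frac1M-\frac{2x}{M+1}+\frac{x^2}{M+2},\]
whose discriminant is $-M(M+2)$ modulo squares. Now apply Krasner's lemma.
\end{proof}

We use the following starting functions, where $e\geq3$ is odd and $\epsilon\neq0$ is sufficiently small:
\[\begin{array}{lll}
n\text{ odd, }\phi=x(x-1):&g_e=x^e(x-1)^2,&h_\epsilon=x^m(x-1)^2(x-\epsilon);\\[2pt]
n\text{ even}:&g_e=(x-1)^e/x^2,&h_\epsilon=(x-1)^{m+1}(1-\epsilon x)/x^2.
\end{array}\]

For odd $n$, $g_e$ is attached to $(e+2)x^{e-2}$, and for even $n$ it is attached to $(e-2)(x-1)^{e-1}$. In both cases $\Lambda$ does not vanish on this polynomial.

For odd $n$, $h_\epsilon'$ is $x^{m-1}(x-1)$ times a quadratic which tends to $x((m+3)x-m-1)$ as $\epsilon\to0$. For even $n$,
\[h_\epsilon'=x^{-3}(x-1)^m\big({-m\epsilon}x^2+(m-1-\epsilon)x+2\big).\]
In both cases the quadratic splits over $k_v$. Let $b$ be its root close to $(m+1)/(m+3)$, respectively to $-2/(m-1)$. Then $h_\epsilon$ is attached to a polynomial $P$ which tends to that of $g_{m+1}$, so $\Lambda(P)\neq0$. This $P$ is a linear polynomial times the square of a split polynomial.

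Let $f_0$ be one of these functions, of degree at most $n$. Apply Lemma \ref{glue} repeatedly with $j=2$, and finish with one step with $j=1$ if $n$ is even and $f_0=g_e$. For any finite set of noncritical values $t$, we obtain a special function $f$ with
\begin{equation}\label{glued}
A_f(t)\cong A_{f_0}(t)\times C.
\end{equation}
The algebra $C$ depends only on $n$ and $\deg f_0$. Its factors are $k_v$ or $k_v[\sqrt{-M(M+2)}]$, with $M+2\leq n$. If $f_0=g_e$, all these $M$ are odd.

We compute $A_{f_0}(t)$ by the following remark. Suppose that $f_0$ has a zero (or a pole) of order $s$ at a rational point, with leading coefficient $\alpha$. Then $f_0=\alpha y^{\pm s}$ in an analytic local coordinate $y$. So for small (or large) $t$ this point contributes the factor $k_v[y]/(y^s-t/\alpha)$ to $A_{f_0}(t)$.

\begin{lemma}\label{tame}
For every $v$ there is a special function over $k_v$ having a $G$-value with tame fibre.
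\end{lemma}

\begin{proof}
Take $f_0=g_3$. For odd $n$ and $t=s^3$ small,
\[A_{f_0}(t)\cong k_v\times k_v[\sqrt{-3}]\times k_v[\sqrt s].\]
For even $n$ and $t=-s$ large, $A_{f_0}(t)\cong k_v\times k_v[\sqrt s]$. In (\ref{glued}), every quadratic factor other than $k_v[\sqrt s]$ is generated by the square root of an integer congruent to $1$ modulo $4$. Choose $s$ in the square class of the product of these integers. Then the discriminant is a square. All factors are tame, because they are unramified when $v\mid2$.
\end{proof}

\begin{lemma}\label{odd}
Let $e$ be odd, with $3\leq e<n$. Let $v\nmid n!$ be such that $-1,2,3,\dots,n$ are squares in $k_v$. Then there is a special function over $k_v$ with $G$-values $t,t'$ such that $e(t)=1$ and $e(t')=e$.
\end{lemma}

\begin{proof}
Take $f_0=g_e$, and consider the values $\pi^{2j}$ with $j$ large. The algebra (\ref{glued}) is the product of $k_v[y]/(y^e-\pi^{2j})$ and a split algebra, and its discriminant is a square. Take $j\equiv0\pmod e$ for $t$ and $j\equiv1\pmod e$ for $t'$.
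\end{proof}

\begin{lemma}\label{two}
Let $v\nmid n!$. There is a special function over $k_v$ with $G$-values $t,t'$ such that $(w_v(t')-w_v(t))/d$ is odd for every generic function sufficiently close to it.
\end{lemma}

\begin{proof}
Put $\psi(t)=1$ if $m\mid e(t)$, and $\psi(t)=0$ otherwise. We distinguish three cases.

\emph{Case $n\neq5$ and $n\neq m+2$.} Here $m\geq4$ and no $e_j$ is divisible by $m$. So $w_v(t)/d\equiv\psi(t)\pmod2$. Take $f_0=h_\epsilon$, whose degree is at most $n$. For $t$ small ($n$ odd) or large ($n$ even), the algebra $A_{f_0}(t)$ is, apart from a possible factor $k_v$,
\begin{equation}\label{hfibre}
k_v[\sqrt{\pm t}]\times k_v[y]/(y^m+t/\epsilon).
\end{equation}
Its discriminant is $\pm\epsilon$ modulo squares, independently of $t$. The algebra $C$ in (\ref{glued}) is unramified. So we can choose $\epsilon$, of even valuation, such that the total discriminant is a square. Now take $v(t)\equiv v(\epsilon)\pmod m$ and $v(t')$ odd. Then $e(t)=1$ and $e(t')=m$.

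In the two remaining cases, $m$ divides $e_j$ only for $t_j=t_*$. Writing $F_*$ for the corresponding factor of $F$, we have
\begin{equation}\label{parity}
w_v(t)/d\equiv\psi(t)+v(F_*(u))\pmod2.
\end{equation}
For fixed $t$, the right hand side is defined and locally constant on $U(k_v)$ as long as $c_1,c_2,t_*$ are distinct and $t$ is a $G$-value. So we may compute it for a function which is not generic. We choose $u$ very small and $u'$ very large. Then $t$ is close to $c_1$ and $t'$ is close to $c_2$. Also $v(F_*(u))=v(F_*(0))$, and $v(F_*(u'))$ is even.

\emph{Case $n=m+2$.} Here $m\geq4$. Take $f=h_\epsilon$ with $v(\epsilon)$ odd. Comparing (\ref{disc}) and (\ref{hfibre}) for large values shows that $v(\kappa)$ is odd. Since $F_*(0)=-\kappa$, it is enough to show that $\psi(t)=\psi(t')=0$.

The value $c_1$ is a unit. The polynomial $x^2(f-t)$ reduces to $(x-1)^{m+1}-\bar c_1x^2$, which has degree $n-1$ and no root of multiplicity greater than $2$. Hence $e(t)\leq2$.

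The value $\epsilon^{m-1}c_2$ is a unit; let $\alpha$ be its reduction. After the substitution $x=X/\epsilon$, the equation $f=t'$ reduces to $X^2(X^{m-1}(1-X)-\alpha)=0$. Again no root has multiplicity greater than $2$, so $e(t')\leq2$.

\emph{Case $n=5$.} Here $m=2$. Take $\phi=x^2-\pi$ and $f=(x^2-\pi)^2(x-1)$, so that $t_*=0$ and
\[f'=(x^2-\pi)(5x^2-4x-\pi).\]
The last factor has a root $b$ of valuation $1$ and a root $b'\equiv4/5$, both in $k_v$. For $P=5(x-b')$ we have $\Lambda(P)=10\pi b'/3\neq0$, so $f$ is special. We find that $c_1\equiv-\pi^2\pmod{\pi^3}$ and that $c_2$ is a unit. Also $\kappa$ is $5$ modulo squares. So $F_*(0)=-\kappa c_1/c_2$ has even valuation.

The reduction of $f-t'$ is $x^4(x-1)-\bar c_2$. It has exactly one multiple root, which is double. The inertia group lies in $A_5$, so it is trivial, and $\psi(t')=0$.

After the substitution $x=\sqrt\pi X$, the equation $f=t$ reduces to $X^2(X^2-2)=0$. So some root has valuation $1/2$, and $\psi(t)=1$. The result follows from (\ref{parity}).
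\end{proof}

\begin{teo}\label{alt}
For every number field $k$ and every $n\geq4$,
\[\rt(k,A_n)=\cl(k)^d,\qquad d=\frac{|A_n|}{2\exp A_n}.\]
\end{teo}

\begin{proof}
The case $n=4$ is proved in \cite{GS1}, so let $n\geq5$. The inclusion $\subseteq$ follows from Theorem \ref{stdisc} and (\ref{ratio}). We prove $\supseteq$.

Let $h$ be the class number of $k$. For each prime $l\mid h$ and each class $y$ of $l$-power order, we will put into the set $T$ of Proposition \ref{pencil} $h^2$ new places in the class $y$, for which $\beta_v/d$ is prime to $l$. When $l$ is odd we may require these places to split completely in any given multiquadratic extension of $k$. This is possible by the Chebotarev theorem, because $y$ acts trivially on the intersection of that extension with the Hilbert class field.

The indices $e_j$ depend only on $n$. There are three cases.
\begin{enumerate}
\item[(a)] $l=2$. We use the local functions and values of Lemma \ref{two}.
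\item[(b)] $l$ is odd and divides every $E(e_j)/d$. Then $l\leq n$ by (\ref{ratio}). Let $e$ be the largest power of $l$ not exceeding $n$. Then $E(e)/d$ is prime to $l$. So $e$ is not among the $e_j$, and in particular $e<n$. We use the local functions and values of Lemma \ref{odd}. They give $\beta_v/d\equiv E(e)/d\not\equiv0\pmod l$.
\item[(c)] $l$ is odd and some $E(e_j)/d$ is prime to $l$. These places are chosen after $f$.
\end{enumerate}

At the places dividing $n!$ take the local functions of Lemma \ref{tame}. By weak approximation on $U$, there is a generic special function $f$ over $k$ close to all the local functions chosen so far. The chosen values remain $G$-values of $f$, with the same fibres.

In case (c), now choose large places at which $F_j$ splits. Take $u_v,u_v'\in\oo_v$ with $F(u_v)$ a unit and $v(F_j(u_v'))=2e_j-1$. By Theorem \ref{spec} we have $w_v(u_v)=0$ and $e(u_v')=e_j$. Hence
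\[\beta_v=-2(e_j-1)E(e_j).\]
By (\ref{ratio}), $l$ does not divide $e_j-1$. So $\beta_v/d$ is prime to $l$.

Among the $h^2$ places belonging to $y$, at least $h$ have the same value of $\beta_v$ modulo $h$. The class $y^{\beta_v}$ generates $\langle y^d\rangle$, so products over subsets of these places give all of $\langle y^d\rangle$. Therefore the products $\prod_{v\in I}[\p_v]^{\beta_v}$, for $I\subseteq T$, exhaust $\cl(k)^d$. By Proposition \ref{pencil}, $\rt(k,G)$ contains $x_0\cl(k)^d=\cl(k)^d$.
\end{proof}

For example, $\rt(k,A_5)=\cl(k)$ and $\rt(k,A_6)=\cl(k)^3$.

Our results also supply nonsolvable starting points for the inductive construction of \cite{Cobbe1,Cobbe2}.

\begin{coroll}
Let $G$ be $S_n$ or $A_n$, with $n\geq5$. Then $G$ is good in the sense of \cite[Definition 2.1]{Cobbe2}. Consequently $\rt(k,H\rtimes G)$ is a group for every number field $k$, every abelian group $H$ of order prime to $n!$ and every action of $G$ on $H$.
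\end{coroll}

\begin{proof}
We have $\rt(k,G)=\cl(k)^d$, with $d=|G|/(2\exp G)$. This gives the first property of good groups. The second and third properties ask that certain powers of ramified primes be realizable. The exponents are $E(e)$ and multiples of $(l-1)|G|/(2e)$, with $e\mid\exp G$, and all of them are multiples of $d$.

The fourth property asks that every nontrivial subextension can be made to ramify outside a given finite set of places. For $S_n$ this follows from Proposition \ref{lower}. For $A_n$ it follows from Proposition \ref{pencil}, since the group is simple. The last assertion is then \cite[Theorem 2.4]{Cobbe2}.
\end{proof}

\end{document}
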